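\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
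\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Serre's uniformity problem for abelian surfaces with quaternionic multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian surface with quaternionic multiplication over a number field of degree $d$, and suppose that its conjugates are pairwise non-isogenous. We prove that the $\ell$-adic Galois image of $A$ contains $\SL_2(\Z_\ell)$ for every prime $\ell>Cd^{80}$, where $C$ is an effective absolute constant. Over fields with no quadratic step the hypothesis on conjugates can be dropped, which solves the quaternionic form of Serre's uniformity problem over these fields. The main case is that of non-split Cartan subgroups. As an application, we bound the exceptional primes of many Prym surfaces of bielliptic Picard curves.
\end{abstract}
\maketitle
\tableofcontents

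\section{Introduction}

Let $k\subset\Qb$ be a number field. We call an abelian surface $A/k$ a \emph{QM surface} if $B=\End(A_{\Qb})\otimes\Q$ is a quaternion division algebra over $\Q$ and all endomorphisms of $A$ are defined over $k$. For each prime $\ell$ not dividing the discriminant $D$ of $B$, such a surface gives a representation
\[\rho_{A,\ell}\colon\Gal_k\to\Aut_B(V_\ell A)\simeq\GL_2(\Q_\ell).\]
We say that $\ell$ is \emph{exceptional} if $\ell\mid D$, or if the image of $\rho_{A,\ell}$ contains no conjugate of $\SL_2(\Z_\ell)$. Ohta \cite{Ohta} proved that each $A$ has finitely many exceptional primes. The quaternionic form of Serre's uniformity problem \cite[\S4.3]{Serre} asks for a bound on these primes that is independent of $A$.

Laga and Shnidman \cite{LS} proved an analogue of Mazur's torsion theorem for a family of surfaces that acquire quaternionic multiplication over $\Qb$. Torsion points on such surfaces can be bounded by reduction modulo small primes. This paper addresses the whole Galois image, which calls for a global method.

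\subsection{Main results}
Say that $k$ has \emph{no quadratic step} if no subfield of $k$ is a quadratic extension of another. For example, this holds if $k$ has degree $d\geq4$ and its Galois closure has group $S_d$ or $A_d$.

\begin{theorem}\label{thm:main}
There is an effective absolute constant $C$ with the following property. Let $k$ be a number field of degree $d$ with no quadratic step. Then every exceptional prime of every QM surface over $k$ is at most $Cd^{80}$.
\end{theorem}

The bound does not depend on the quaternion algebra or on the order $\End(A)$. The theorem often covers infinitely many $\Qb$-isomorphism classes over a single field. This happens for instance when $k$ is a totally imaginary $S_4$-quartic field in which $2$ and $3$ are inert, since the Shimura curve of discriminant $6$ is then a projective line whose $k$-points come from surfaces over $k$ \cite{Jordan}.

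Over an arbitrary number field we prove the same bound under a condition on the conjugates of $A$. Here we also allow the endomorphisms to be defined over an extension. If $\calO\subset B$ is a maximal order and $p\mid D$, let $\p$ be the two-sided maximal ideal above $p$, so that $\calO/\p\simeq\F_{p^2}$.

\begin{theorem}\label{thm:general}
Let $k$ be any number field of degree $d$. Let $A/k$ be an abelian surface such that $\calO=\End(A_{\Qb})$ is a maximal order in a quaternion division algebra of discriminant $D$. Suppose that
\begin{enumerate}
\item[(a)] the $d$ conjugates of $A$ are pairwise non-isogenous over $\Qb$, and
\item[(b)] $\Gal_k$ acts trivially on $\calO/\p$ for some prime $p\mid D$.
\end{enumerate}
Then every exceptional prime of $A$ over its endomorphism field is at most $Cd^{80}$.
\end{theorem}

Condition (a) is empty when $k=\Q$, and condition (b) is automatic when $A$ is a QM surface over $k$.

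\subsection{Bielliptic Picard curves}
Let $P_{a,b}$ be the Prym surface of the smooth curve $y^3=x^4+ax^2+b$. If it is geometrically simple, its geometric endomorphism ring is a maximal order of discriminant $6$ \cite[\S6.1]{LS}.

\begin{corollary}\label{cor:prym}
There is an effective absolute bound for the exceptional primes of a geometrically simple $P_{a,b}$ over its endomorphism field, in each of the following cases:
\begin{enumerate}
\item $a,b\in\Q(\sqrt{-3})$, and $P_{a,b}$ is not geometrically isogenous to its complex conjugate;
\item $a,b\in\Q$, and $b(a^2-4b)$ is a square.
\end{enumerate}
\end{corollary}

\subsection{Methods}
An exceptional prime gives a point $x$ of small degree on a Shimura curve $X$ of large level $N$. The period theorem shows that the Faltings height $h(x)$ is at least of order $N^{1/2}/d$. Like Bilu and Parent \cite{BP}, we contradict such a lower bound with an upper bound. They use formal immersions at a cusp and Runge's method, but $X$ has no cusps. We prove that $h(x)\ll N^{1/2-1/39+\eps}$ using N\'eron--Tate heights instead.

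Let $Z$ be the sum of the conjugates of $x$ and of certain Atkin--Lehner translates. The operator that multiplies each newform $f$ by $L(f,1)$ kills $Z$. The functional equation turns this into a relation between a short sum and a long sum of Hecke translates of $Z$. On the other hand, the height pairing of two distinct points of $X$ is bounded above by a small quantity. We use these facts twice.
\begin{enumerate}
\item Together with the positivity of the height pairing, they force $Z$ to have very small N\'eron--Tate height (Proposition \ref{prop:small}).
\item The long sum has many fixed points, and hence a large negative trace. A formula of Mumford type then shows that $h(x)$ is small as well (\S\ref{subsec:height}).
\end{enumerate}
The first step is what makes the non-split Cartan case accessible. There the divisors of fixed points can have height about $N^{1/2}$, so the second step alone would not beat the period theorem.

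\subsection{Previous results}
For elliptic curves over $\Q$, Mazur \cite{Mazur} treated the Borel case and Bilu--Parent \cite{BP} the split Cartan case. Darmon and Merel \cite{DM} noticed that auxiliary level structure produces rank zero quotients at non-split Cartan level. Le Fourn \cite{LeFourn} and Lemos \cite{Lemos} obtained uniformity theorems from such quotients, using the cusps. For us a prime dividing $D$ plays the role of the auxiliary level.

For QM surfaces with fixed $\ell$ and $D$, the index of the $\ell$-adic image is uniformly bounded \cite{Arai,CT}. Arai and Momose \cite{AM} treat the Borel case over certain fixed fields. Lombardo \cite{Lombardo} bounds the exceptional primes in terms of the height of $A$. We know of no earlier proof of a uniform bound in the non-split Cartan case.

Our use of $L(f,1)$ comes from Merel's winding quotient \cite{Merel}. Proposition \ref{prop:heights} makes Mumford's inequality \cite{Mumford} uniform in the level. Parent \cite{Parent} earlier combined these two ideas to bound heights of quadratic points on $X_0(p)$. The auxiliary operator in \S\ref{subsec:small} resembles Soundararajan's resonators \cite{Sound}.

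Turcas \cite{Turcas} has recently deduced Serre uniformity for elliptic curves from the Bombieri--Lang conjecture. He reports that in December 2026 Alp\"oge announced proofs of that conjecture, of Vojta's conjecture, and of an explicit bound in Serre's problem for elliptic curves, releasing the statements without the proofs. One expects these conjectures to give at least a qualitative form of our theorems, with no hypotheses on $k$ or $A$. We make no use of them.

\subsection{Future work}
We do not solve the quaternionic uniformity problem in full. The essential obstacle arises when $x$ is conjugate to its image under the full Atkin--Lehner involution. Then $Z$ lies in the part of the Jacobian where every $L(f,1)$ vanishes, and our relation is empty. This is the case for a general $P_{a,b}$ over $\Q$. We have also made no attempt to optimize the exponent $80$.

\subsection{Structure of paper}
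Section \ref{sec:curves} introduces the curves and proves the lower bound for $h(x)$. Section \ref{sec:heights} compares N\'eron--Tate and Faltings heights, and \S\ref{sec:fixed} counts fixed points of Hecke correspondences. The upper bound for $h(x)$ is proved in \S\ref{sec:points}, and the results above are deduced in \S\ref{sec:images}.

\subsection{Notation and conventions}
\begin{itemize}
\item All implied constants are effective and depend at most on $\eps$.
\item We write $a\lesssim b$ if $a\leq C_\eps N^\eps b$ for every $\eps>0$, where $N$ is the level defined in \S\ref{subsec:basic}. This bound is \emph{one-sided}: $a$ may be negative. We write $a=\tO(b)$ if $|a|\lesssim b$. The symbol $o(1)$ refers to $N\to\infty$.
\item We write $h(A)$ for the stable Faltings height, shifted by an absolute constant so that $h\geq1$ on abelian surfaces. An isogeny of degree $n$ changes $h$ by at most $\frac12\log n$.
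\item The letter $q$ denotes a prime, and $\tau(n)$ is the number of divisors of $n$.
\end{itemize}

\section{Shimura curves and their Jacobians}\label{sec:curves}

\subsection{Basic definitions}\label{subsec:basic}
Let $B$ be an indefinite quaternion division algebra over $\Q$ of discriminant $D$, with maximal order $\calO$; see \cite{Voight} for background. The Shimura curve $X^D/\Q$ is the coarse moduli space of abelian surfaces with an action of $\calO$. A point is \emph{non-CM} if the endomorphism ring of the surface equals $\calO$. If $A$ and $A'$ are isogenous and non-CM, then $\Hom_\calO(A,A')\simeq\Z$, and the degree of every $\calO$-linear isogeny is a square.

Let $\ell>D^2$ be a prime. Throughout \S\S\ref{sec:curves}--\ref{sec:points}, we work with a curve $X$ and integers $N_1\mid N$ of one of three types.
\begin{enumerate}
\item[(A)] $X=X^D$, and $N=N_1=D$.
\item[(B)] $X=X_0^D(\ell)$, and $N=N_1=D\ell$.
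\item[(C)] $X$ parametrizes surfaces $A$ together with a subfield $\F_{\ell^2}\subset\End_\calO(A[\ell])$, so its level is the normalizer of a non-split Cartan subgroup. Here $N=D\ell^2$ and $N_1=D$.
\end{enumerate}
In each case $X$ is smooth, projective and geometrically connected over $\Q$. Let $J$ be its Jacobian. The Hodge bundle $\lambda\in\Pic(X)\otimes\Q$ has degree
\[V=\tfrac16\varphi(D)\deg(X\to X^D),\qquad\text{so that}\qquad N\lesssim V\ll N.\]
Put $\xi=\lambda/V$. We identify a divisor $Z$ on $X_{\Qb}$ with the class of $Z-(\deg Z)\xi$ in $J(\Qb)\otimes\R$. This space carries the N\'eron--Tate pairing $\la\,,\ra$, normalized to be minus the arithmetic intersection pairing, with norm $\|\cdot\|$. For $T\in\End(J)\otimes\R$, let $\|T\|$ be its operator norm and $\tr T$ its trace on holomorphic differentials.

\subsection{Hecke operators}\label{subsec:hecke}
For $a\mid N_1$, let $w_a$ be the Atkin--Lehner involution. For $m$ prime to $N$, let $C_m$ be the correspondence sending $A$ to the sum of its quotients by $\calO$-stable subgroups isomorphic to $(\Z/m\Z)^2$. It has degree $m\prod_{q\mid m}(1+1/q)$. The usual Hecke operators are $T_n=\sum_{k^2\mid n}C_{n/k^2}$, and
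\begin{equation}\label{eq:hecke}
T_mT_n=\sum_{j\mid(m,n)}jT_{mn/j^2}.
\end{equation}
Indices of $C_m$ and $T_n$ are always prime to $N$. All these correspondences are defined over $\Q$, are symmetric, commute with each other, and multiply $\xi$ by their degrees. The Weil bounds give $\|C_m\|\ll m^{1/2+\eps}$.

In types (B) and (C), let $J_{\rm old}\subset J$ be generated by the pullbacks of the Jacobian of $X^D$ under the degeneracy maps. In type (A), let $J_{\rm old}=0$. Then $\dim J_{\rm old}\ll N^{1/3}$. Let $J_{\rm new}$ be the orthogonal complement.

By the Jacquet--Langlands correspondence, $J_{\rm new}$ is isogenous over $\Q$ to a product of modular abelian varieties $A_f$, where the $f$ are newforms of weight $2$ on $\Gamma_0(N)$. In type (C), only forms with Atkin--Lehner eigenvalue $+1$ at $\ell$ occur. This is Chen's theorem, which rests on an identity between permutation representations of $\GL_2(\F_\ell)$ \cite{dSE} and so applies equally to Shimura curves.

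On the $f$-eigenspace, $T_n$ acts by $a_n(f)$ and $w_q$ acts by $a_q(f)$ for $q\mid D$. In type (B) the involution $w_\ell$ acts by $-a_\ell(f)$, and in type (C) we have $a_\ell(f)=0$. Since $D$ has an even number of prime factors, the root number of $f$ is the eigenvalue of $-w_{N_1}$. The functional equation therefore gives, for every $Y>0$,
\begin{equation}\label{eq:afe}
L(f,1)=\sum_{n\geq1}\frac{a_n(f)}{n}\Bigl(\exp(-2\pi n/Y)-w_{N_1}\exp(-2\pi nY/N)\Bigr).
\end{equation}
Finally, $A_f(\Q)$ is finite whenever $L(f,1)\neq0$ \cite{KL,Kato}.

\subsection{A lower bound for heights}

\begin{lemma}\label{lem:period}
Let $A$ be a QM surface with $\End(A)=\calO$ over a field of degree $d$. In types \textup{(B)} and \textup{(C)}, suppose that the Galois image in $\Aut_\calO(A[\ell])$ lies in a Borel subgroup or a non-split Cartan subgroup, respectively. Then
\[N^{1/2}\ll d\,\bigl(h(A)+\log(dN)\bigr).\]
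\end{lemma}

\begin{proof}
We use the period theorem of Gaudron and R\'emond \cite[Th\'eor\`eme 1.3]{GR}. For a geometrically simple polarized abelian surface $(A',\mathcal L)$ over a field of degree $d$, and any nonzero period $\omega$, it gives
\begin{equation}\label{eq:GR}
(\deg_{\mathcal L}A')^{1/2}\ll d\,\|\omega\|_{\mathcal L}^2\max\bigl(h(A'),\log(d\|\omega\|_{\mathcal L}^2)\bigr).
\end{equation}

Write $A(\C)=B_\R/\calO$, with complex structure given by right multiplication by an element $I$ with $I^2=-1$. On the trace zero part of $B_\R$, change the sign of $\nrd$ on the orthogonal complement of $I$. This gives a positive definite form that dominates $|\nrd|$. For this form, the trace zero elements of $\calO$ form a lattice of covolume $O(D)$. It has no nonzero vector of length less than $1$, as $B$ is a division algebra. So its covering radius is $O(D)$.

Choose a lattice point $\mu$ nearest to $cDI$, where $c$ is a large absolute constant. Then $\nrd\mu\asymp D^2$ and $|\trd(\mu I)|\asymp D$. Up to sign, $(a,b)\mapsto\trd(\mu a\bar b)$ is a Riemann form on $\calO$ with Pfaffian $D\nrd\mu$. The period $1$ has squared length $|\trd(\mu I)|$. This polarization is Galois invariant because all endomorphisms are.

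In type (A), take $A'=A$. Otherwise identify $A[\ell]$ with $\calO/\ell\calO$. Galois acts through right multiplication by units of a subring of index $N/D$. This subring is itself a Galois stable subgroup of $A[\ell]$. The quotient $A'$ of $A$ by it is isomorphic to $B_\R/\calO'$, where $\calO'\subset\calO$ is the preimage of the subring. The Riemann form has Pfaffian $N\nrd\mu$ on $\calO'$, and $1$ is still a period. Since $h(A')\leq h(A)+O(\log N)$, the lemma follows from \eqref{eq:GR} with $\omega=1$.
\end{proof}

\section{N\'eron--Tate heights on Shimura curves}\label{sec:heights}

\subsection{Three estimates}
Let $T\in\End(J)\otimes\R$ be self-adjoint. There is a symmetric class on $J$ with canonical height $P\mapsto\la P,TP\ra$. Let $M_T\in\Pic(X)\otimes\R$ be its pullback under $x\mapsto x-\xi$. It has degree $2\tr T$, and we put
\[z_T=M_T-2(\tr T)\xi\in J(\Q)\otimes\R.\]
This is linear in $T$. If $T$ is induced by a correspondence $\Gamma=w_aC_m$, then
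\begin{equation}\label{eq:MT}
M_T=2(\deg\Gamma)\xi-\Delta^*\Gamma,
\end{equation}
where $\Delta\colon X\to X\times X$ is the diagonal.

\begin{proposition}\label{prop:heights}
Let $x,y\in X(\Qb)$.
\begin{enumerate}
\item If $x\neq y$, then $\la x,y\ra\lesssim(h(x)+h(y))/N$.
\item We have $\|x\|^2\lesssim h(x)$.
\item For each self-adjoint $T$ there is a real number $c_T$, independent of $x$, such that
\[\la x,Tx\ra=\frac{2\tr T}{V}h(x)-\la x,z_T\ra+c_T+\tO(\|T\|).\]
\end{enumerate}
\end{proposition}

We first remove the elliptic points. Choose distinct primes $r_1,r_2\equiv11\pmod{12}$ that do not divide $N$, with $r_i\ll\log N$. Let $\pi\colon X'\to X$ add $\Gamma_0(r_1r_2)$-structure, and put $V'=V\deg\pi$. Both $r_i$ are inert in $\Q(\sqrt{-1})$ and $\Q(\sqrt{-3})$. Hence a $\Gamma_0(r_i)$-structure leaves only the automorphisms $\pm1$, in every characteristic other than $r_i$.

If $\pi(x')=x$, then $\la x,y\ra=\la x',\pi^*y\ra$ and $\|x\|^2\leq(\deg\pi)\|x'\|^2$. The operator $T'=\pi^*T\pi_*$ satisfies $\la x',T'x'\ra=\la x,Tx\ra$ and $z_{T'}=\pi^*z_T$. Its trace and norm are $\deg\pi$ times those of $T$. Since $\deg\pi\lesssim1$, it is enough to prove the proposition for $X'$.

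\subsection{Green functions}
At each place $v$ of $\Q$, give $\lambda$ the metric that defines $h$. This metric is semipositive. Write its curvature on the analytic curve $X'_{\C_v}$ as $V'\mu_v$, where $\mu_v$ is a probability measure. At finite places we use Berkovich spaces. Let $G_v(x,y)$ be the symmetric Green function with
\[dd^c_xG_v(x,y)=\mu_v-\delta_y,\qquad\int G_v(x,y)\,d\mu_v(y)=0;\]
see \cite{Zhang93,Zhang95} for this formalism. Under a finite covering with compatible measures, the Green function downstairs is the sum over a fibre of the Green function upstairs.

On the integral moduli stack of $X^D$, the Hodge bundle is isomorphic to the relative dualizing sheaf \cite[Proposition 3.2]{KRY}. At infinity, this isomorphism identifies the Faltings metric with $c$ times the hyperbolic metric, where $|\log c|\ll\log D$ \cite[\S3]{KRY}, \cite{Yuan}. We obtain a metric on the tangent bundle of $X'$ at every place. Define
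\[\theta_v(x)=\lim_{y\to x}\bigl(G_v(x,y)+\log|t(x)-t(y)|_v\bigr),\]
where $t$ is a local coordinate with $\|dt\|_v=1$ at $x$.

\begin{lemma}\label{lem:green}
There are numbers $c_v\geq0$, almost all zero, with $\sum_vc_v\ll\log^2N$, such that
\[G_v\geq-c_v/V'\qquad\text{and}\qquad|\theta_v|\leq c_v.\]
\end{lemma}

\begin{proof}
At a prime not dividing $Nr_1r_2$, the curve has good reduction. Then $G_v\geq0$ and $\theta_v=0$, so we take $c_v=0$. We show that one can take $c_\infty\ll\log N$, and $c_q\ll\log q\log N$ at the remaining primes.

\emph{The infinite place.} The hyperbolic surface $X'(\C)$ has area $2\pi V'$. Its injectivity radius is bounded below by an absolute constant, since hyperbolic elements have integral traces. Its first Laplace eigenvalue is at least $3/16$, by Selberg's theorem and Jacquet--Langlands. In terms of the heat kernel $k_t$,
\[G_\infty(x,y)=2\pi\int_0^\infty\Bigl(k_t(x,y)-\frac1{2\pi V'}\Bigr)dt.\]
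For $t\geq1$ the integrand is $O(e^{-3t/16})$. Using this for $t\geq6\log V'$, and $k_t\geq0$ for smaller $t$, gives $G_\infty\geq-O(\log V'/V')$. For $t\leq1$ and $y$ near $x$, the kernel $k_t$ differs by $O(1)$ from the heat kernel of the hyperbolic plane. Hence $\theta_\infty=O(\log D)$.

\emph{Primes $q\mid D$.} By the \v Cerednik--Drinfeld theorem \cite{BC}, the skeleton of $X'_{\C_q}$ is a connected $(q+1)$-regular graph. It has $n=V'/(q-1)$ vertices and edges of length $\log q$, and $\mu_q$ is uniform on the vertices. The adjacency eigenvalues other than $\pm(q+1)$ come from cusp forms of weight two, so they have absolute value at most $2\sqrt q$. On vertices,
\[G_q(a,b)=\frac{\log q}{q+1}\int_0^\infty\Bigl(k_t(a,b)-\frac1n\Bigr)dt,\]
where $k_t\geq0$ is now the kernel of the continuous time random walk, and $|k_t-1/n|\leq e^{-t/18}$. As before,
\[-O(\log q\log V'/V')\leq G_q(a,b)\leq O(\log q).\]
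On the rest of the skeleton, $G_q$ is obtained by linear interpolation in each variable, plus a term between $0$ and $\log q$ when both points lie on one edge. Off the skeleton, one retracts both points and adds a nonnegative term. Moreover $\theta_q(x)=G_q(\bar x,\bar x)$, where $\bar x$ is the retraction of $x$. This gives both bounds.

\emph{Primes $q\mid Nr_1r_2/D$.} Let $X''$ be the curve obtained from $X'$ by forgetting the level structure at $q$. It has good reduction at $q$, and $X'\to X''$ is \'etale. Let $\zeta\in X''_{\C_q}$ be the point corresponding to the special fibre. Let $\widetilde X$ be a connected component of the full level $q$ covering of $X''_{\C_q}$, with Hodge degree $\widetilde V$ and normalized curvature $\tilde\mu$.

The points of $\widetilde X$ above $\zeta$ are indexed by the lines $L\subset\F_q^2$: at the point $\zeta_L$, the line $L$ is the kernel of reduction. This is \cite[Theorem 13.7.6]{KM}, whose proof by Serre--Tate theory applies to Shimura curves; compare \cite[\S4]{Buzzard}. Thus $\tilde\mu$ gives mass $1/(q+1)$ to each $\zeta_L$.

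Fix $L$, and pull back the metrized Hodge bundle under the map $\widetilde X\to X''$ given by $A\mapsto A/L$. The isogeny identifies this pullback with $\lambda$, and the logarithms of the two metrics differ by $O(\log q)$. On the component of $X_0(q)$ where $L$ is the kernel of Frobenius, this map has degree $q$. On the other component it has degree $1$. So the new normalized curvature gives mass $q/(q+1)$ to $\zeta_L$ and, by symmetry, equal masses to the other $\zeta_{L'}$. It therefore equals
\[\tilde\mu+(1-1/q)(\delta_{\zeta_L}-\tilde\mu).\]
Hence $\delta_{\zeta_L}-\tilde\mu$ has a potential of size $O(\log q/\widetilde V)$, and the Green functions for $\tilde\mu$ and $\delta_{\zeta_L}$ differ by $O(\log q/\widetilde V)$. The second of these is nonnegative by the maximum principle. Summing over a fibre of $\widetilde X\to X'_{\C_q}$ gives $G_q\geq-O(\log q/V')$.

Summing $G_q$ over a fibre of $X'\to X''$ gives the Green function of $X''$, whose function $\theta_q$ is zero. The lower bound just proved therefore implies $\theta_q\leq O(\log q)$ on $X'$.

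For the opposite bound, let $t$ be a coordinate on a residue disc of $X''$, centred at the image of $x$. We claim that $A[q]$ is constant on the disc $|t|<|q|^2$. Indeed, lift a $q$-torsion point at $t=0$ to a section $P(t)$ of the universal deformation. Then $qP(t)$ lies in the formal group and vanishes at $t=0$. So $P(t)-\exp(q^{-1}\log(qP(t)))$ converges on this disc and is a $q$-torsion section.

It follows that $x$ lies in an open disc that maps isomorphically onto $|t|<|q|^2$. This disc has no mass for $\mu_q$. If $\eta$ is its boundary point, then
\[\theta_q(x)=G_q(\eta,\eta)-2\log q\geq-O(\log q).\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:heights}}
We work on $X'$. Local functions evaluated at algebraic points are averaged over the embeddings into $\C_v$ of a common field of definition. Let $\kappa$ be the arithmetic self-intersection of $\lambda/V'$. It is nonnegative, because $\lambda$ is semipositive and $h\geq0$ \cite{Zhang95}. The theorem of Faltings and Hriljac, together with adjunction, gives
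\begin{align*}
\la x,y\ra&=\frac{h(x)+h(y)}{V'}-\kappa-\sum_vG_v(x,y)\qquad(x\neq y),\\
\|x\|^2&=\Bigl(1+\frac2{V'}\Bigr)h(x)-\kappa-\sum_v\theta_v(x).
\end{align*}
Parts (1) and (2) now follow from Lemma \ref{lem:green}.

For (3), give $M_T$ the pullback of the canonical metric on $J$. Let $\nu_{T,v}$ be its curvature, and put
\[\Phi_{T,v}(x)=\int G_v(x,y)\,d\nu_{T,v}(y).\]
Multiplying the metric by $\exp(-\Phi_{T,v})$ changes the curvature to $2(\tr T)\mu_v$, and so induces a flat metric on $z_T$. The height attached to this flat bundle is $-\la x,z_T\ra$ up to a constant. Thus
\[\la x,Tx\ra=\frac{2\tr T}{V'}h(x)-\la x,z_T\ra+c_T-\sum_v\Phi_{T,v}(x).\]
It remains to show that $\Phi_{T,v}\ll c_v\|T\|$. By linearity we may assume that $0\leq T\leq1$.

Suppose first that $T=1$. The Poincar\'e bundle pulls back to $\mathrm{pr}_1^*\xi+\mathrm{pr}_2^*\xi-\Delta(X')$ on $X'\times X'$. Its canonical metric and the metric defined by $\lambda$ and $G_v$ are both flat on the fibres of both projections, so they agree up to a constant. Restricting to the diagonal gives $\Phi_{1,v}=\theta_v-\int\theta_v\,d\mu_v$. Hence $|\Phi_{1,v}|\leq2c_v$.

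In general, $\nu_{T,v}$ and $\nu_{1-T,v}$ are positive measures of mass at most $V'+2$. By Lemma \ref{lem:green}, both $\Phi_{T,v}$ and $\Phi_{1-T,v}$ are at least $-2c_v$. Their sum is $\Phi_{1,v}$, so both are $O(c_v)$. \qed

\begin{corollary}\label{cor:old}
For $x\in X(\Qb)$, the projection of $x$ to $J_{\rm old}$ satisfies $\|x_{\rm old}\|^2\lesssim N^{-2/3}h(x)$.
\end{corollary}

\begin{proof}
In type (C), we have $\|x_{\rm old}\|^2=\|\pi_1x\|^2/\deg\pi_1$, where $\pi_1\colon X\to X^D$ has degree $\ell(\ell-1)/2$. In type (B), the two degeneracy maps $\pi_1,\pi_2$ satisfy
\[(\pi_{i*}\pi_j^*)_{i,j}=\begin{pmatrix}\ell+1&T_\ell\\T_\ell&\ell+1\end{pmatrix}\geq(\sqrt\ell-1)^2,\]
where $T_\ell$ is the Hecke operator on $X^D$. So $\|x_{\rm old}\|^2\ll(\|\pi_1x\|^2+\|\pi_2x\|^2)/\ell$, and here $\ell>N^{2/3}$. In both cases we conclude by Proposition \ref{prop:heights}(2) for $X^D$.
\end{proof}

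\section{Fixed points of Hecke correspondences}\label{sec:fixed}

From now on $N$ is larger than a suitable absolute constant.

\subsection{CM points}
Put $X_1=X$ in types (A) and (B), and $X_1=X^D$ in type (C). This curve is attached to an Eichler order $\calO_1\subset\calO$ of reduced discriminant $N_1$. A CM point $y$ of $X_1$ is represented by the fixed point in the upper half plane of an imaginary quadratic field $K\subset B$. Its \emph{order} is $R_y=K\cap\calO_1$.

By Eichler's formula \cite[Chapter 30]{Voight}, there are at most $\tau(N_1)\#\Pic(R)$ points with a given order $R$. There are at least $\#\Pic(R)$ such points if $R$ is maximal and all primes dividing $N_1$ ramify in $R$.

\begin{lemma}\label{lem:cm}
Let $R$ be an imaginary quadratic order of discriminant $\mathfrak d$. The sum of $h(y)$ over all $y\in X_1(\Qb)$ with $R_y\supset R$ is $\ll N^\eps|\mathfrak d|^{1/2+\eps}$.
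\end{lemma}

\begin{proof}
Let $R$ have conductor $c$ in the maximal order $R_K$, whose discriminant is $\mathfrak d_K$. The number of points is $\ll N^\eps c^{1+\eps}\#\Pic(R_K)$. For each of them, the period lattice has index at most $c^4$ in the $R_K$-module that it generates. So the surface has an isogeny of degree at most $c^4$ to a product of elliptic curves with CM by $R_K$. Therefore $h(y)\ll1+\log c+h_W(j_K)$, where $h_W(j_K)$ is the Weil height of their $j$-invariants.

These $j$-invariants are algebraic integers. Summing over the reduced forms $(a,b,*)$ of discriminant $\mathfrak d_K$, of which there are $O(a^\eps)$ for each $a$, gives
\[\#\Pic(R_K)\,(1+h_W(j_K))\ll\sum_{(a,b,*)}\frac{|\mathfrak d_K|^{1/2}}{a}\ll|\mathfrak d_K|^{1/2+\eps}.\qedhere\]
\end{proof}

We will also use Tatuzawa's theorem \cite{Tatuzawa}: for each $\eps>0$, the effective bound $\#\Pic(R_K)\gg|\mathfrak d_K|^{1/2-\eps}$ holds for all imaginary quadratic fields $K$ with at most one exception. Applying this and Lemma \ref{lem:cm} to the two fields $\Q(\sqrt{-N_1r_i})$ shows that
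\begin{equation}\label{eq:smallpoint}
\inf_{y\in X(\Qb)}h(y)\lesssim1.
\end{equation}

\subsection{Divisors of fixed points}
The correspondence $w_aC_m$ is given by the elements $\gamma\in\calO_1$ of reduced norm $am$ which are primitive (divisible by no integer greater than $1$) and normalize $\calO_1$ at the primes dividing $a$. They satisfy $a\mid\trd\gamma$. We say that a non-central such $\gamma$ \emph{fixes} a CM point $y\in X(\Qb)$ if it lies in the order of $y$ and, in type (C), its reduction modulo $\ell$ normalizes the chosen subfield $\F_{\ell^2}$.

For $(a,m)\neq(1,1)$, let $F_{a,m}=\Delta^*(w_aC_m)$. This is an effective divisor. Each branch of the correspondence meets the diagonal transversally, so the multiplicity of $y$ is at most the number of $\gamma$ that fix $y$. The same bound holds for $F_{1,1}=\sum_y(1-1/e_y)y$, where $e_y$ is the order of the elliptic point $y$. The canonical class of $X$ is $\lambda-F_{1,1}$, so \eqref{eq:MT} gives
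\begin{equation}\label{eq:zF}
z_{w_aC_m}=-F_{a,m}\quad\text{in }J(\Q)\otimes\R,\text{ for all }(a,m).
\end{equation}
Taking degrees in \eqref{eq:MT} gives
\begin{equation}\label{eq:lefschetz}
2\tr(w_aC_m)=2\deg C_m-\deg F_{a,m}\quad\text{for }(a,m)\neq(1,1).
\end{equation}

\begin{lemma}\label{lem:many}
Fix $\eps>0$. For all primes $q\nmid N$ with at most one exception, $\deg F_{N_1,q}\gg(Nq)^{1/2-\eps}$.
\end{lemma}

\begin{proof}
Let $K=\Q(\sqrt{-N_1q})$. At least $\#\Pic(R_K)$ points of $X_1$ have order $R_K$, and $\gamma=\sqrt{-N_1q}$ fixes each of them. In types (A) and (B) we conclude by Tatuzawa's theorem.

In type (C), a subfield $\F_{\ell^2}$ of $\mathrm M_2(\F_\ell)$ is determined by its line of trace zero elements. It is normalized by $\gamma$ exactly when this line contains $\gamma$ or is orthogonal to $\gamma$. The plane orthogonal to $\gamma$ is nondegenerate, so the number of such subfields lies between $(\ell-1)/2$ and $\ell+2$. Since $R_K^\times=\{\pm1\}$, they give distinct points of $X$.
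\end{proof}

\begin{proposition}\label{prop:z}
Let $M=N^{1/2}\log^2N$, and let $T=\sum_{a\mid N_1}\sum_{m\leq M}t_{a,m}w_aC_m$ with $t_{a,m}=\tO(1/m)$. Then $\|T\|$, $\|z_T\|$ and $|c_T|$ are all $\lesssim N^{1/4}$.
\end{proposition}

\begin{proof}
The bound for $\|T\|$ follows from the bound for $\|C_m\|$. For $y\in X(\Qb)$, let $\beta(y)$ be the sum of $1/m$ over all $\gamma$ that fix $y$ and have $m\leq M$. By \eqref{eq:zF}, the class $z_T$ is the difference of two effective real divisors with multiplicities $\lesssim\beta(y)$. Applying Proposition \ref{prop:heights}(1) and (2) to each of them gives
\begin{equation}\label{eq:zbound}
\|z_T\|^2\lesssim\sum_y\beta(y)^2h(y)+\frac1N\Bigl(\sum_y\beta(y)h(y)\Bigr)^2.
\end{equation}
Write $\beta=\beta_0+\beta_1$, according to whether $\trd\gamma$ is zero or not.

An order contains only one pair $\pm\gamma$ of primitive elements of trace zero. For given $a$ and $m$, the points fixed by such a $\gamma$ have order containing $\Z[\sqrt{-am}]$. In type (C), each point of $X_1$ has at most $\ell+2$ fixed lifts, as in the proof of Lemma \ref{lem:many}. By Lemma \ref{lem:cm}, these points have total height $\lesssim(Nm)^{1/2}$. Hence
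\[\sum_y\beta_0(y)h(y)\lesssim\sum_{m\leq M}(N/m)^{1/2}\lesssim N^{3/4},\qquad\sum_y\beta_0(y)^2h(y)\lesssim N^{1/2}.\]

Now suppose that $\trd\gamma\neq0$. In type (C) we have $4am\leq4DM<\ell^2$, because $\ell>D^2$. So $\gamma$ modulo $\ell$ is not a scalar and has nonzero trace. The only subfield that it can normalize is $\F_\ell[\gamma]$, which is the reduction of the order. Thus, in all types, each point of $X_1$ has at most one lift $y$ with $\beta_1(y)\neq0$.

Let $\mathfrak d$ be the discriminant of the order of $y$. Then $\gamma=(at+s\sqrt{\mathfrak d})/2$ for nonzero integers $s,t$ with $4am=a^2t^2+s^2|\mathfrak d|$. Therefore
\[\beta_1(y)\leq\sum_{a\mid N_1}\ \sum_{0<|s|\leq N}\ \sum_{t\neq0}\frac{4a}{a^2t^2+s^2|\mathfrak d|}\lesssim|\mathfrak d|^{-1/2}.\]
Put $a_1=\gcd(a,\mathfrak d)$. As $a$ is squarefree and divides $s^2\mathfrak d$, the quotient $a/a_1$ divides $s$. So $\mathfrak d$ is a multiple of $a_1$ with $|\mathfrak d|\leq4a_1M$, and only $\lesssim M$ discriminants occur. Lemma \ref{lem:cm} gives
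\[\sum_y\beta_1(y)^2h(y)\lesssim\sum_y\beta_1(y)h(y)\lesssim M.\]
Substituting in \eqref{eq:zbound} yields $\|z_T\|^2\lesssim N^{1/2}$.

To bound $c_T$, evaluate Proposition \ref{prop:heights}(3) at a point of small height provided by \eqref{eq:smallpoint}. Every other term in that formula is $\tO(N^{1/4})$.
\end{proof}

\section{Points of small degree}\label{sec:points}

\begin{definition}
A non-CM point $x_0\in X^D(\Qb)$ is \emph{admissible} if there is a prime $p\mid D$ such that every Galois conjugate of $x_0$ that is isogenous to $x_0$ equals $w_ax_0$ for some $a\mid D/p$.
\end{definition}

\begin{theorem}\label{thm:height}
Let $N$ be sufficiently large. Let $x\in X(\Qb)$ have degree at most $N^{1/40}$, and suppose that its image in $X^D$ is admissible. Then $h(x)\lesssim N^{1/2-1/39}$.
\end{theorem}

We fix $x$ and $p$ for the rest of this section. Put $H=h(x)$; we may assume that $H\geq N^{1/4}$. Let $w=w_p$ and $U=\{w_a:a\mid N_1/p\}$, and let $e=\frac1{\#U}\sum_{u\in U}u$. Let $\Sigma$ be the orbit of $x$ under $\Gal_\Q\times U$, and put
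\[Z=\sum_{y\in\Sigma}y,\qquad d_Z=\#\Sigma\lesssim N^{1/40}.\]
Then $Z\in J(\Q)\otimes\R$ and $eZ=Z$. Every $y\in\Sigma$ has $H/2\leq h(y)\leq2H$.

\subsection{Hecke translates of $Z$}
Call the correspondences $uC_m$ with $m>1$, and $uwC_m$ with $m\geq1$, \emph{moving}. Here $u\in U$.

\begin{lemma}\label{lem:moving}
If $\Gamma=uw^iC_m$ is moving and $y,y'\in\Sigma$, then $\la y,\Gamma y'\ra\lesssim m\log^2(2m)H/N$.
\end{lemma}

\begin{proof}
Since $U$ preserves $\Sigma$, we may take $u=1$. Suppose that $y$ occurs in $w^iC_my'$, where $i\in\{0,1\}$. Then a generator of $\Hom_\calO(A_{y'},A_y)\simeq\Z$ has degree $(p^im)^2$. By admissibility, there is also an $\calO$-linear isogeny between these surfaces whose degree involves only primes dividing $N_1/p$. This forces $p^im=1$, which is excluded.

So Proposition \ref{prop:heights}(1) applies to $y$ and each of the $O(m\log2m)$ points of $\Gamma y'$. These points have height $O(H+\log m)$.
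\end{proof}

We now rewrite \eqref{eq:afe} in terms of these correspondences. Define
\[\sum_k\frac{\epsilon_k}{k^s}=(1-p^{-2s})^{-1}\prod_{q\mid D/p}(1-q^{-s})^{-1}\prod_{q\nmid N}(1-q^{-2s})^{-1},\]
with the extra factor $(1+\ell^{-s})^{-1}$ on the right in type (B). On an $f$-eigenspace of $J_{\rm new}$ on which $e=1$, the formulas of \S\ref{subsec:hecke} give
\[\sum_n\frac{a_n(f)}{n^s}=\Bigl(\sum_k\frac{\epsilon_k}{k^s}\Bigr)\Bigl(1+\frac w{p^s}\Bigr)\sum_m\frac{C_m}{m^s},\qquad w_{N_1}=w.\]
Put $\alpha(t)=\sum_k\epsilon_kk^{-1}\exp(-2\pi kt)$ for $t\geq0$. This function is decreasing, and
\begin{equation}\label{eq:alpha}
\tfrac12\exp(-2\pi t)\leq\alpha(t)\lesssim\exp(-2\pi t),\qquad\alpha(0)-\alpha(t)\lesssim t^{1/4}.
\end{equation}
The upper bounds follow from $\sum|\epsilon_k|k^{-3/4}\lesssim1$. Monotonicity and the lower bound are clear when all $\epsilon_k\geq0$. In type (B) they follow by first summing over powers of $\ell$, which gives alternating series with decreasing terms for both $\alpha$ and $-\alpha'$.

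For $1\leq Y\leq N$, define
\[S(Y)=e\sum_m\frac{C_m}m\Bigl(\alpha(m/Y)+\frac wp\,\alpha(pm/Y)\Bigr),\qquad\text{so that}\qquad\|S(Y)\|\lesssim Y^{1/2}.\]

\begin{lemma}\label{lem:relation}
The restriction of $S(Y)-wS(N/Y)$ to $J_{\rm new}$ is independent of $Y$. Moreover,
\[\la Z,S(Y)Z\ra-\la Z,wS(N/Y)Z\ra=\tO(d_Z^2HN^{-1/6}).\]
\end{lemma}

\begin{proof}
By \eqref{eq:afe}, this operator acts on the $f$-eigenspace as $L(f,1)e$. It therefore kills $J_{\rm new}(\Q)\otimes\R$. It has norm $\lesssim N^{1/2}$, and $\|Z_{\rm old}\|^2\lesssim d_Z^2HN^{-2/3}$ by Corollary \ref{cor:old}.
\end{proof}

\subsection{The divisor $Z$ is almost torsion}\label{subsec:small}

\begin{proposition}\label{prop:small}
We have $\|Z\|^2\lesssim d_Z^2HN^{-1/13}$.
\end{proposition}

\begin{proof}
Put $Y=N^{1/13}$, $Y^*=N/Y$, $Y_1=Y\log^2N$ and $E=d_Z^2H/Y$. Let
\[b_m=\la Z,C_mZ\ra,\qquad b_m'=\la Z,wC_mZ\ra,\qquad Q=\sum_{1<m\leq Y_1}\frac{\max(0,-b_m)}m.\]
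By Lemma \ref{lem:moving},
\begin{equation}\label{eq:onesided}
b_m/m\lesssim\log^2(2m)E/Y^*\quad(m>1),\qquad b_m'/m\lesssim\log^2(2m)E/Y^*\quad(m\geq1).
\end{equation}
We will prove the two inequalities
\begin{equation}\label{eq:two}
b_1\leq\bigl(\tfrac54+o(1)\bigr)Q+\tO(E),\qquad Q\leq\bigl(\tfrac34+o(1)\bigr)b_1+\tO(E).
\end{equation}
Since $15/16<1$, they imply $\|Z\|^2=b_1\lesssim E$.

Lemma \ref{lem:relation} says that
\[\sum_m\frac{g_mb_m}m=\sum_m\frac{g_m'b_m'}m+\tO(E),\]
where
\[g_m=\alpha(m/Y)-\alpha(pm/Y^*)/p,\qquad g_m'=\alpha(m/Y^*)-\alpha(pm/Y)/p.\]
We have $0\leq g_m'\leq\alpha(m/Y^*)$, so the right side is $\lesssim E$ by \eqref{eq:onesided}. Likewise $-g_m\leq\alpha(m/Y^*)$, so the terms on the left with $m>1$ and $g_m<0$ contribute at least $-\tO(E)$. The terms with $m>Y_1$ and $g_m>0$ contribute $o(1)b_1$, by \eqref{eq:alpha} and $|b_m|\leq\|C_m\|b_1$.

Next, $g_1\geq(1-1/p-o(1))\alpha(0)$ by \eqref{eq:alpha}. If $p\geq5$, we use $g_m\leq\alpha(0)$. If $p\leq3$, then $pm/Y^*\leq m/Y$, so $g_m\leq(1-1/p)\alpha(0)$. In both cases $g_m\leq(\frac54+o(1))g_1$, and the first inequality in \eqref{eq:two} follows.

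For the second, let $\mathcal R=\sum_{n\leq Y^6}T_n/n$. Put $\Lambda(t)=\sum_{j\leq t,\,(j,N)=1}1/j$. By \eqref{eq:hecke},
\[\mathcal R^2=\sum_{m\leq Y^{12}}\frac{\varrho_m}mC_m,\qquad\varrho_m=\sum_{(k,N)=1}\frac1{k^2}\sum_{ab=mk^2}\Lambda\Bigl(\frac{Y^6}{\max(a,b)}\Bigr).\]
Here $0\leq\varrho_m\lesssim1$ and $1\leq\varrho_1\leq\sigma\Lambda(Y^6)$, where $\sigma=\sum_{(k,N)=1}\tau(k^2)/k^2$. Let $1<m\leq Y_1$ and choose a prime $q\mid m$. Comparing Euler factors at $q$ gives
\[\sum_{(k,N)=1}\frac{\tau(qk^2)}{k^2}=\frac2{1+q^{-2}}\,\sigma\geq\frac85\,\sigma.\]
The terms with $k>\log N$ contribute $o(1)$ to this sum, uniformly in $q$. Since $\tau(mk^2)\geq\tau(qk^2)$, we obtain
\[\varrho_m\geq\bigl(\tfrac85-o(1)\bigr)\sigma\Lambda(Y^5/\log^4N).\]
M\"obius inversion gives $\Lambda(t)=\frac{\varphi(N)}N(\log t+O(\log\log N))+O(\tau(N)/t)$. Hence $\Lambda(Y^5/\log^4N)=(\frac56+o(1))\Lambda(Y^6)$, and so $\varrho_m\geq(\frac43-o(1))\varrho_1$.

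Finally $Y^{12}=Y^*$. Using \eqref{eq:onesided} for the positive $b_m$ with $m>1$, we find
\[0\leq\|\mathcal RZ\|^2=\sum_m\frac{\varrho_mb_m}m\leq\varrho_1b_1-\bigl(\tfrac43-o(1)\bigr)\varrho_1Q+\tO(E).\]
This is the second inequality in \eqref{eq:two}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:height}}\label{subsec:height}
We now take $Y=N^{2/39}$ and $Y^*=N/Y=N^{37/39}$. Put $c=\alpha(p/Y^*)/p$ and
\[T=wS(Y^*)-ce.\]
This is a combination of moving correspondences with nonnegative coefficients, of total degree $\lesssim Y^*$. We estimate $\sum_{y\in\Sigma}\la y,Ty\ra$ from below and from above.

By Lemma \ref{lem:relation} and Proposition \ref{prop:small},
\[|\la Z,TZ\ra|\lesssim Y^{1/2}\|Z\|^2+d_Z^2HN^{-1/6}\lesssim d_Z^2HN^{-2/39}.\]
By Lemma \ref{lem:moving}, the sum of $\la y,Ty'\ra$ over distinct $y,y'\in\Sigma$ is $\lesssim d_Z^2HN^{-2/39}$. Therefore
\begin{equation}\label{eq:below}
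-\sum_{y\in\Sigma}\la y,Ty\ra\lesssim d_Z^2HN^{-2/39}.
\end{equation}

In the other direction, we first compute the trace of $T$. For primes $q\in[Y^*,2Y^*]$ not dividing $N$, the coefficient of $w_{N_1}C_q$ in $T$ is $\gg N^{-\eps}/Y^*$. Apply \eqref{eq:lefschetz} to every term of $T$, using Lemma \ref{lem:many} for these terms and $\deg F_{a,m}\geq0$ for the others. Since $(NY^*)^{1/2}=N^{38/39}$ exceeds $Y^*$ by a power of $N$, we get
\begin{equation}\label{eq:trace}
-\tr T\gg N^{38/39-\eps}.
\end{equation}

The operator $T$ is too long for Proposition \ref{prop:z}, so we shorten it. By Lemma \ref{lem:relation}, it agrees on $J_{\rm new}$ with
\[S(Y)-S(N^{1/2})+wS(N^{1/2})-ce.\]
Let $T_0$ be obtained from this expression by discarding the terms with $m>N^{1/2}\log^2N$. Proposition \ref{prop:z} applies to $T_0$. The difference $T-T_0$ has norm $O(N^{-2})$ on $J_{\rm new}$ and norm $\lesssim N^{1/2}$ on $J_{\rm old}$. As $\dim J_{\rm old}\ll N^{1/3}$, we have $\tr T_0=\tr T+\tO(N^{5/6})$, so \eqref{eq:trace} holds for $T_0$ as well. Corollary \ref{cor:old} gives
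\[\la y,Ty\ra=\la y,T_0y\ra+\tO(HN^{-1/6})\qquad(y\in\Sigma).\]
Summing Proposition \ref{prop:heights}(3) for $T_0$ over $\Sigma$, we obtain
\[\sum_{y\in\Sigma}\la y,Ty\ra=\frac{2\tr T_0}V\sum_{y\in\Sigma}h(y)-\la Z,z_{T_0}\ra+\tO\bigl(d_ZN^{1/4}+d_ZHN^{-1/6}\bigr).\]

Compare this with \eqref{eq:below}, and bound $\la Z,z_{T_0}\ra$ by the Cauchy--Schwarz inequality. The result is
\[d_ZHN^{-1/39}\lesssim N^{1/4}\|Z\|+d_ZN^{1/4}+d_Z^2HN^{-2/39}.\]
Since $d_Z\lesssim N^{1/40}$, the last term can be absorbed into the left side. Proposition \ref{prop:small} then gives
\[H\lesssim H^{1/2}N^{1/4-1/78}+N^{1/4+1/39}.\]
Hence $H\lesssim N^{1/2-1/39}$. \qed

\section{Galois images}\label{sec:images}

\subsection{Admissible surfaces}

\begin{theorem}\label{thm:admissible}
Let $A$ be a QM surface with $\End(A)=\calO$ over a number field of degree $d$. Suppose that its point on $X^D$ is admissible. Then every exceptional prime of $A$ is $\ll d^{80}$.
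\end{theorem}

\begin{proof}
Suppose that $A$ satisfies the hypothesis of Lemma \ref{lem:period} for one of the three types, over a field of degree $d'$. It then defines a point of degree at most $d'$ on $X$. If $N$ is large and $d'\leq N^{1/40}$, Lemma \ref{lem:period} gives $h(A)\gg N^{1/2-1/40}$, contradicting Theorem \ref{thm:height}. Thus $N\ll(d')^{40}$.

Type (A) shows that $D\ll d^{40}$, so it remains to bound an exceptional prime $\ell>D^2$. The Galois image in $\Aut_\calO(A[\ell])\simeq\GL_2(\F_\ell)$ does not contain $\SL_2(\F_\ell)$. Indeed, since $\ell\geq5$, the $\ell$-adic image would otherwise contain $\SL_2(\Z_\ell)$.

By the classification of subgroups of $\GL_2(\F_\ell)$ \cite[\S2]{Serre}, there is an extension of degree at most $60$ over which the image lies in a Borel subgroup or in a non-split Cartan subgroup. Types (B) and (C) now give $\ell\leq N\ll d^{40}$.
\end{proof}

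\subsection{Proof of Theorem \ref{thm:main}}
Exceptional primes are invariant under isogeny over $k$. So we may assume that $\End(A)=\calO$ is maximal, and it is enough to find a $k$-isogenous surface that is admissible.

Let $G\supset\Gal_k$ be the group of $\sigma\in\Gal_\Q$ for which $A^\sigma$ is geometrically isogenous to $A$. By the Skolem--Noether theorem, for each $\sigma\in G$ there is a $B$-linear quasi-isogeny $\phi_\sigma\colon A^\sigma\to A$. It is unique up to $\Q^\times$. The map
\[G\to\Q_{>0}^\times/\Q^{\times2},\qquad\sigma\mapsto(\deg\phi_\sigma)^{1/2},\]
is a homomorphism that is trivial on $\Gal_k$. If it were nontrivial, the fixed field of $G$ would have a quadratic extension inside $k$. So it is trivial, and we can scale $\phi_\sigma$ to have degree $1$. It is then unique up to sign.

The maps $\phi_\sigma\circ\sigma$ now define an action of $G$ on the set of $\calO$-stable lattices in the adelic Tate module $\bigl(\prod_qT_qA\bigr)\otimes\Q$. The lattice $\prod_qT_qA$ is fixed by $\Gal_k$, so its orbit is finite. The sum of the lattices in this orbit is fixed by $G$. It defines a surface $A_0$ with an action of $\calO$, isogenous to $A$ over $k$, such that $A_0^\sigma\simeq A_0$ compatibly with $\calO$ for all $\sigma\in G$. Thus $A_0$ is admissible, and Theorem \ref{thm:admissible} applies. \qed

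\subsection{Proof of Theorem \ref{thm:general}}
The endomorphism field of $A$ has degree at most $12$ over $k$ \cite{DR}. By Theorem \ref{thm:admissible}, it suffices to show that the point $x_0\in X^D(\Qb)$ defined by $A$ is admissible.

By (a), any $\sigma\in\Gal_\Q$ with $x_0^\sigma$ isogenous to $x_0$ lies in $\Gal_k$. Such a $\sigma$ acts on $\calO$ as conjugation by an element $b\in B^\times$ that normalizes $\calO$. Then $x_0^\sigma=w_ax_0$, where $a$ is the product of the primes dividing $D$ at which $\nrd b$ has odd valuation. Conjugation by $b$ is nontrivial on $\calO/\p$ exactly when $p\mid a$. So (b) gives $a\mid D/p$. \qed

\subsection{Proof of Corollary \ref{cor:prym}}
Condition (a) of Theorem \ref{thm:general} holds in both cases, so we check (b). By \cite[\S\S6.1--6.2]{LS}, we have $\calO=\Z[\omega,j]$, where $\omega^2+\omega+1=0$ and $j^2=2$. The endomorphism $\omega$ is defined over $\Q(\sqrt{-3})$. An element $\sigma$ multiplies $j$ by a root of unity in $\Z[\omega]$ of the same order as $\delta^\sigma/\delta$, where $\delta^6=16b(a^2-4b)$.

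In case (1), take $p=2$. The field $\calO/\p=\F_4$ is generated by $\omega$, which is Galois invariant. In case (2), take $p=3$. The field $\calO/\p=\F_9$ is generated by $j$. As $\delta^3\in\Q$, the Galois group multiplies $j$ by powers of $\omega$, and $\omega\equiv1\pmod\p$. \qed

\end{document}
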